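\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\noi}{\noindent}
\newcommand{\vex}{\operatorname{vex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\vskip.2cm\noindent}

\title{Sequential equilibria and credible threats in repeated games of incomplete information on one side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noi {\bf Abstract:} We study subgame perfection in undiscounted repeated games with one informed player. Every such game, with any number of players, has a sequential equilibrium. It even has a uniform equilibrium in which every action has positive probability in every state after every history. The only topological tool is Kakutani's theorem, so we also obtain a short proof of the existence theorem of Simon, Spie\.z and Toru\'nczyk. On the other hand, the perfect folk theorem fails. On an open set of two-player games with two states and two actions each, there is a Nash payoff that stays away from the payoffs of all approximately perfect equilibria. The cause is an explicit lower bound on what the uninformed player can credibly be held to. For two players we place the sequential equilibrium payoffs between two sets of Hart's type, and we describe exactly the payoffs of equilibria with boundedly many informative stages.

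\section{Introduction}

In an undiscounted repeated game with complete information it is easy to make threats credible. A punishment can last long enough to deter and still be too short to change the long run average of those who carry it out. Hence Nash and subgame perfect equilibria have the same payoffs, which is the perfect folk theorem of Aumann and Shapley (1994) and Rubinstein (1994). When one player knows a state of nature that the others do not, this reasoning has a gap. Her most severe punishment may make use of what she knows. She can end the punishment, but she cannot take back what it has revealed.

The theory of non-zero-sum games of this kind was begun by Aumann, Maschler and Stearns in 1968; see Aumann and Maschler (1995). It has two main theorems, both about Nash equilibria. Hart (1985) described the equilibrium payoffs by means of bimartingales. Existence was proved by Sorin (1983) for two states, and in general by Simon, Spie\.z and Toru\'nczyk (1995) through a theorem of Borsuk--Ulam type.

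Simon, Spie\.z and Toru\'nczyk (2020) extended subgame perfection to {\em subgame bundles}, parts of a game that begin at a commonly known set of vertices. They obtained perfect equilibria of finite games whose continuation payoffs have a homological spanning property. Repeated games are their motivating continuations, but inside the repeated game no perfection is required. They end by asking which beliefs should be held in a bundle that has probability zero. In a repeated game every history of actions begins a subgame bundle. We ask what is left of the two main theorems when the play must be in equilibrium in all of these bundles.

First, existence survives in a strong form. With one informed player and any number of uninformed ones there is a sequential equilibrium, and it can be taken completely mixed (Theorem 3). Every history then has positive probability, so the problem of choosing beliefs disappears.

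Second, no algebraic topology is needed for this. One application of Kakutani's theorem replaces the theorem of Borsuk--Ulam type (Theorem 1). It also handles a finite game tree followed by repeated games (Theorem 4).

Third, the perfect folk theorem does not survive. An explicit convex function $\psi$ of the belief bounds the payoff of the uninformed player from below, even if perfection is required only approximately (Theorem 5). This bound excludes Nash payoffs on an open set of games (Corollary 2).

Fourth, Hart's theorem has a replacement. We give an inner and an outer bound for the sequential equilibrium payoffs (Theorem 6), and an exact description when information is released at boundedly many stages (Theorem 7). We do not have an exact description without that restriction.

\gap {\bf Example 1:}

\gap There are two equally likely states, and Player One knows which one holds. She chooses $U$ or $D$, and Player Two chooses $L$ or $R$.
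$$\mbox{State 0}\quad \begin{matrix} & L & R\\ U & (1,0) & (0,0)\\ D & (-3,-2) & (-3,-2)\end{matrix}
\qquad\quad
\mbox{State 1}\quad \begin{matrix} & L & R\\ U & (1,0) & (0,1)\\ D & (-3,4) & (-3,4)\end{matrix}$$
Playing $(U,L)$ forever is the outcome of a Nash equilibrium. It gives Player One her greatest payoff, $1$, and it gives Player Two $0$. If he ever plays $R$, she plays $D$ forever in State 0 and $U$ forever in State 1, which holds him to $-\frac12$. A punishment that ignores the state would be of no use, since against it $R$ earns him at least $\frac12$.

\gap Carrying out the threat discloses the state. Once State 1 is known, Player Two gets at least $1$. Once State 0 is known, an equilibrium must give Player One at least the $0$ that she secures with $U$. Then $D$ has frequency at most $\frac14$, and Player Two gets at least $-\frac12$. So by provoking the punishment and then returning to equilibrium play he gets at least $\frac14$.

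\gap One might hope to do better by disclosing the state in part, or very slowly, or through rare mistakes. We shall see that none of this helps. Every sequential equilibrium gives Player Two at least $\frac14$. The two payoffs add up to at most $1$, so Player One gets at most $\frac34$ on average.

\gap Sequential rationality in repeated games of incomplete information has been studied mainly with discounting. Bergin (1989) considered the Markov structure of equilibria, and H\"orner and Lovo (2009) considered belief-free equilibria, which need not exist. Cripps and Thomas (2003) and P\k{e}ski (2008, 2014) studied patient players who know their own payoffs. P\k{e}ski showed, under his assumptions, that Nash payoffs are approximated by those of {\em finitely revealing} sequential equilibria, and we borrow this notion from him. When the uninformed player knows his payoffs, punishing him requires no information, so the difficulty of Example 1 does not arise. We know of no earlier treatment of perfection in the undiscounted model with general payoffs.

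\gap Several of our tools are classical. Joint plans and jointly controlled lotteries are due to Aumann, Maschler and Stearns. The passage between strategies and bimartingales follows Hart (1985); see also Aumann and Hart (1986). Punishments of finite length come from Aumann and Shapley (1994), and the informed player is punished by the method of Blackwell (1956).

\gap Section 2 contains the fixed point argument. In Section 3 we construct sequential equilibria. Section 4 deals with the limits of credible threats and with the description of payoffs, and Section 5 lists some open questions.

\section{Joint plans}

There are $N\ge2$ players and a finite set $K$ of states. Player $n$ has a finite set $I_n$ of at least two actions, and $I=\prod_n I_n$. In the game $\Gamma(p)$ a state $k$ is drawn once according to $p\in\Delta(K)$ and told to Player One only, who is then of {\em type} $k$. At stages $1,2,\dots$ the players choose actions simultaneously. Actions are observed by all, and payoffs are not observed. In state $k$ the profile $i\in I$ pays $A^k(i)$ to Player One and $B_n^k(i)$ to Player $n\ge2$. After a change of scale all payoffs lie in $[-1,1]$. Type $k$ is {\em present} at $p$ if $p^k>0$, and {\em absent} otherwise.

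\gap A {\em contract} is a distribution $\gamma\in\Delta(I)$, to be thought of as long run frequencies. Its expected payoffs in the various states form vectors $A(\gamma),B_n(\gamma)\in\R^K$. For $q,p\in\Delta(K)$ let $a(q)$ be the minmax of Player One for the one-stage payoff $q\cdot A$, and $b_n(p)$ the minmax of Player $n$ for the payoff $p\cdot B_n$. In both cases the opponents use independent mixed actions. The functions $a$ and $b=(b_n)_{n\ge2}$ are continuous. Put
$$Y=\{y\in[-1,1]^K \mid q\cdot y\ge a(q)\mbox{ for all }q\in\Delta(K)\}.$$
Let $G$ be the set of $(y,\beta,p)\in Y\times[-1,1]^{N-1}\times\Delta(K)$ for which some contract $\gamma$ satisfies
$$A(\gamma)\le y,\qquad p\cdot A(\gamma)=p\cdot y,\qquad \beta_n=p\cdot B_n(\gamma)\quad(n\ge2).$$
Such a contract pays exactly $y^k$ to each present type. For a function $f$ on $\Delta(K)$ we write $G_f=\{(y,\beta,p)\in G\mid \beta\ge f(p)\}$. The sets $G$ and $G_b$ are compact.

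\gap If $A(\gamma)\le y$ for some contract $\gamma$, define
$$m^k(y)=\max\{A^k(\gamma)\mid A(\gamma)\le y\}.$$
As the value of a linear program, $m^k$ is concave and Lipschitz on its domain. We call $y$ {\em tight} if $m^k(y)=y^k$ for all $k$.

\gap {\bf Definition:} A {\em joint plan} at $p$ with payoff $(y,\beta)$ is a representation of $(y,\beta,p)$ as a finite convex combination $\sum_s\lambda_s(y,\beta_s,p_s)$ of points of $G_b$ with the same first coordinate $y$.

\gap {\bf Theorem 1.} {\it At every $p\in\Delta(K)$ there is a joint plan whose vector $y$ is tight.}

\gap For two players this is essentially the theorem of Simon, Spie\.z and Toru\'nczyk (1995), and our contribution here is the proof. We give Player One one message for each of the inequalities that define $Y$. The reply to a message guarantees the corresponding inequality, whether or not the message is ever sent.

\gap {\it Proof.} 1). For $p',q\in\Delta(K)$ let
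$$\Phi(p',q)=\{\gamma\in\Delta(I)\mid q\cdot A(\gamma)\ge a(q)\mbox{ and }p'\cdot B_n(\gamma)\ge b_n(p')\mbox{ for all }n\ge2\}.$$
This set is convex, and $\Phi$ has a closed graph. It is non-empty, because it contains every Nash equilibrium of the one-stage game with payoffs $q\cdot A$ and $p'\cdot B_n$.

2). Suppose that $p$ has full support. Fix a finite set $Q\subset\Delta(K)$ of messages and $0<\eps<1/|Q|$. Let $X$ be the set of distributions on $Q$ that give at least $\eps$ to every message. For $x=(x^k)\in X^K$ put
$$\lambda_q=\sum_kp^kx^k(q),\qquad p_q^k=p^kx^k(q)/\lambda_q .$$
By Kakutani's theorem, applied on $X^K\times\Delta(I)^Q$, there are $x$ and $(\gamma_q)_{q\in Q}$ such that $\gamma_q\in\Phi(p_q,q)$ for each $q$, and each $x^k$ maximizes $\sum_qx^k(q)A^k(\gamma_q)$ over $X$.

Let $\eps\to0$ along a sequence for which $x$, the $p_q$ and the $\gamma_q$ converge, and keep the same letters for the limits. Put $y^k=\max_{q\in Q}A^k(\gamma_q)$. Then $y$ is tight, and
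$$q\cdot y\ \ge\ q\cdot A(\gamma_q)\ \ge\ a(q)\qquad\mbox{for every }q\in Q.$$
If $\lambda_q>0$ and $p_q^k>0$, then $x^k(q)>0$ and so $A^k(\gamma_q)=y^k$. Thus the points $(y,(p_q\cdot B_n(\gamma_q))_n,p_q)$ with the weights $\lambda_q>0$ meet all the conditions for a joint plan at $p$, except that the inequalities defining $Y$ are known only for $q\in Q$.

3). By Carath\'eodory's theorem we may keep at most $|K|+N$ of these points without changing their mean. Let $Q$ run through an increasing sequence of sets with dense union, and pass to a convergent subsequence. All the conditions, tightness included, are closed, and in the limit $y\in Y$. A prior without full support is a limit of priors with full support, and the same compactness applies. \hfill$\Box$

\section{Sequential equilibria}

A {\em history} $h$ is a finite sequence of action profiles. A profile $\sigma$ of behaviour strategies assigns to each $h$ mixed actions $\sigma_1^k(h)$ for the types of Player One and $\sigma_n(h)$ for the other players. An {\em assessment} is a pair $(\sigma,\mu)$ in which $\mu(h)\in\Delta(K)$ is the belief after $h$ and $\mu(\emptyset)=p$. As in Kreps and Wilson (1982), it is {\em consistent} if it is a pointwise limit of assessments that have priors of full support, completely mixed strategies and beliefs given by Bayes' rule. Consistency implies that
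\begin{equation}\label{bayes}
\mu^k(h,i)\sum_l\mu^l(h)\,\sigma_1^l(h)(i_1)=\mu^k(h)\,\sigma_1^k(h)(i_1)\qquad\mbox{for all }h,\ i,\ k.
\end{equation}
The {\em $T$-stage payoff after $h$} is the expected average payoff in the $T$ stages that follow $h$. For type $k$ it is computed in state $k$. For an uninformed player the state is drawn according to $\mu(h)$.

\gap {\bf Definition:} A consistent assessment is a {\em sequential equilibrium} if the following holds for every history $h$, for every type of Player One and for every other player. The $T$-stage payoff after $h$ converges as $T\to\infty$, and the upper limit of the greatest $T$-stage payoff obtainable by a deviation does not exceed this limit.

\gap We denote the limits by $y^k(h)$ and $\beta_n(h)$. Their values at $h=\emptyset$ form the {\em payoff} of the equilibrium. For $h=\emptyset$ the condition above is the usual definition of a {\em uniform equilibrium}.

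\gap Call an action of Player One {\em unexpected} at $h$ if no type present at $\mu(h)$ uses it. Beliefs are {\em passive} if they satisfy (\ref{bayes}) and do not change after unexpected actions.

\gap {\bf Lemma 1.} {\it An assessment with passive beliefs is consistent.}

\gap {\it Proof.} Give prior probability $\eps$ to each type absent at $p$. At a history of length $t$, consider an action that type $k$ does not use. Give it probability $\eps^{2^{-t-2}}$ if $k$ is present and the action is unexpected, and probability $\eps$ otherwise. Scale down the remaining probabilities, and perturb the other players in any way; their moves contribute a factor independent of $k$, which we omit.

Fix $h$ and let $\eps\to0$. A type present at $\mu(h)$ was present at all earlier beliefs. The joint probability of such a type $k$ and of $h$ is $(1+o(1))\,c\,\mu^k(h)\,\eps^e$, where $c>0$ and $e\le\sum_t2^{-t-2}=\frac12$ do not depend on $k$. A type absent at $\mu(h)$ has picked up a factor $\eps$, either in the prior or at the stage where it became absent. So the conditional probabilities tend to $\mu(h)$. \hfill$\Box$

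\gap {\bf Lemma 2.} {\it Let $y\in Y$ lie in the domain of the $m^k$. The uninformed players have strategies against which, whatever Player One does, the expected sum of $A^k$ over $t$ stages is at most $t\,m^k(y)+c\sqrt t$ for all $k$ and $t$. The constant $c$ depends only on the payoffs.}

\gap {\it Proof.} Let $S_t$ be the sum of the vectors $A(i)-y$ over the first $t$ stages, and $S_t^+$ its positive part. If $S_t^+\ne0$, take $q\in\Delta(K)$ proportional to it, and let the uninformed players hold $q\cdot A$ to $a(q)\le q\cdot y$ at the next stage. Then $\Ex|S_{t+1}^+|^2\le\Ex|S_t^+|^2+4|K|$. Hence the expected frequencies $\gamma$ of the first $t$ stages satisfy $A^l(\gamma)\le y^l+2\sqrt{|K|/t}$ for all $l$. Now use that $m^k$ is Lipschitz. \hfill$\Box$

\gap A {\em bimartingale} is an infinite rooted tree in which each node has finitely many children, reached with given positive probabilities, together with labels
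$$z_v=(y_v,\beta_v,p_v)\in[-1,1]^K\times[-1,1]^{N-1}\times\Delta(K).$$
The label of each node $v$ is the mean of the labels of its children. Moreover $v$ is either a {\em signalling node}, whose children all have first coordinate $y_v$, or a {\em lottery node}, whose children all have last coordinate $p_v$. The labels along a random path converge almost surely to a point $z_\infty=(y_\infty,\beta_\infty,p_\infty)$. For a compact set $S$, let $S^*$ be the set of root labels of the bimartingales with $z_\infty\in S$ almost surely.

\gap {\bf Fact 1} (Hart 1985). {\it Let $N=2$ and let $p$ have full support. Then $(y,\beta)$ is a uniform equilibrium payoff of $\Gamma(p)$ if and only if $(y,\beta,p)\in G_{\vex b}^*$, where $\vex b$ is the greatest convex function below $b$.}

\gap {\bf Theorem 2.} {\it If $(y,\beta,p)\in G_b^*$, then $\Gamma(p)$ has a sequential equilibrium with passive beliefs in which the uninformed players get $\beta$ and each type $k$ gets $m^k(y)$. For a present type, $m^k(y)=y^k$. If all the $p_v$ in the bimartingale have full support, the equilibrium is completely mixed.}

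\gap {\it Proof.} 1). We may assume that each node $v$ has two equally likely children $v0$ and $v1$. Indeed, a finite splitting is a succession of splittings into two points. A splitting into $z'$ and $z''$ can be done by fair steps: move either to the nearer end of $[z',z'']$ or the same distance the other way, until an end is reached. This stops almost surely. It changes neither the law of $z_\infty$ nor the property of full support.

Choose measurably a contract $\gamma_\infty$ that witnesses $z_\infty\in G_b$, and put $\gamma_v=\Ex[\gamma_\infty\mid v]$. Then $y_v\in Y$ and $A(\gamma_v)\le y_v$, and $\gamma_v\to\gamma_\infty$ along almost every path.

2). We describe the strategies. Divide each of $I_1$ and $I_2$ into two non-empty parts labelled $0$ and $1$. To {\em send a bit} is to choose uniformly within the corresponding part. The players keep track of a current node $v$, at first the root. Round $r=1,2,\dots$ consists of $|K|+1$ talk stages followed by a block of $r$ stages. At talk stages everybody randomizes uniformly unless told otherwise.

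If some type is absent at $p_v$, then at the first talk stage the present types send $0$ and the absent types send $1$. The bit $1$ is then called a {\em claim}. If all types are present, the first stage is ignored and there is no claim.

After a claim, the next $|K|$ stages name a state. An absent type $k$ sends $1$ at the $k$-th of them and $0$ at the others. The first $1$ determines the named state $l$, which is a fixed state if no $1$ is sent. The node does not change. The contract of the round is a $\gamma$ with $A(\gamma)\le y_v$ and $A^l(\gamma)=m^l(y_v)$.

If there is no claim, the second talk stage moves the node to a child $vs$, and the contract of the round is $\gamma_{vs}$. At a signalling node $s$ is the bit of Player One, and a present type $k$ sends $s$ with probability $p_{vs}^k/(2p_v^k)$. At a lottery node Players One and Two send fair bits, and $s$ is their sum modulo $2$.

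In the block the players follow a fixed sequence of $r$ action profiles. It is chosen so that among its first $t$ terms each $i\in I$ occurs $t\gamma(i)+O(1)$ times, where $\gamma$ is the contract of the round. (Always take next the profile that is furthest behind.) When somebody first leaves the sequence, the player with the least index among those who left is punished for the rest of the block, and meanwhile randomizes uniformly. With $v$ the current node, Player One is punished by the strategies of Lemma 2 for $y_v$. Player $n\ge2$ is punished by the mixed actions that hold $p_v\cdot B_n$ to $b_n(p_v)$. Finally, at each stage of the block each player {\em trembles} with probability $r^{-3}$ to a uniformly chosen action. Nothing in a block depends on the type.

The passive belief at any history is $p_v$, where $v$ is the current node. It is consistent by Lemma 1. If all the $p_v$ have full support, there are no claims and all the mixed actions above have full support.

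3). A tremble occurs in block $r$ with probability at most $Nr^{-2}$, so trembles change the expected total payoff of the block by $O(1)$. If the block is played at the node $v$ with the contract $\gamma$, the expected totals satisfy the following.
\begin{itemize}
\item[(i)] If all conform, type $k$ gets $rA^k(\gamma)+O(1)$ and Player $n$ gets $r\,p_v\cdot B_n(\gamma)+O(1)$.
\item[(ii)] Whatever type $k$ does, she gets at most $r\,m^k(y_v)+O(\sqrt r)$.
\item[(iii)] Whatever Player $n\ge2$ does, he gets at most $r\max\{p_v\cdot B_n(\gamma),b_n(p_v)\}+O(1)$.
\end{itemize}
For (ii) and (iii), cut the block at the first departure from the sequence. In (ii) use $A^k(\gamma)\le m^k(y_v)$ and Lemma 2.

Now fix a history $h$ with current node $v$, and let $v_r$ be the node in block $r$ after $h$. Among the next $T$ stages, the talk stages, the two incomplete rounds and the error terms above contribute $O(T^{3/4})$, uniformly over deviations. We may disregard them.

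4). Consider Player $n\ge2$. With the state drawn from $p_v$ there are no further claims. Whatever he does, the nodes follow the fair random walk from $v$, and the conditional distribution of the state in block $r$ is $p_{v_r}$. By (iii) his best $T$-stage payoffs have upper limit at most
$$\Ex\big[\max\{p_\infty\cdot B_n(\gamma_\infty),\,b_n(p_\infty)\}\mid v\big]=\Ex[\beta_{\infty,n}\mid v]=\beta_{v,n}.$$
By (i) he gets this amount by conforming.

5). Consider type $k$. Whatever she does, $y_{v_r}$ is a martingale, because she cannot influence the lotteries and her other choices leave $y$ unchanged. So $m^k(y_{v_r})$ is a supermartingale, and by (ii) she can get at most $m^k(y_v)\le y_v^k$.

Suppose that she is present at $p_v$ and conforms. The law of the path of nodes then has density $p_\infty^k/p_v^k$ with respect to the fair random walk. Hence almost surely $\gamma_{v_r}\to\gamma_\infty$ and $p_\infty^k>0$, which gives $A^k(\gamma_\infty)=y_\infty^k$. By (i) her payoff is the expectation of $y_\infty^k$, namely $y_v^k$. In particular $m^k(y_v)=y^k_v$.

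Suppose that she is absent at $p_v$. By conforming she claims and names $k$ in every later round, and gets $m^k(y_v)$. There is one exception, when $h$ ends with a first talk stage without a claim, so that the node must move once more. In that case both her payoff and the bound on her deviations are the mean of $m^k(y_{v0})$ and $m^k(y_{v1})$. \hfill$\Box$

\gap {\bf Theorem 3.} {\it Every game $\Gamma(p)$ has a sequential equilibrium. If $p$ has full support, it has one in which every player uses every action with positive probability after every history and in every state.}

\gap {\it Proof.} Take a joint plan $z=\sum_s\lambda_sz_s$ at $p$ from Theorem 1, with all $\lambda_s>0$. It is a bimartingale that is constant after one signalling step, so Theorem 2 gives the first statement.

For the second, put $z_{s,t}=(1-2^{-t})z_s+2^{-t}z$ for $t\ge1$. All these points have the same $y$, and their last coordinates have full support. Split $z$ into the points $z_{s,1}$ with probabilities $\lambda_s$. Split $z_{s,t}$ into $z$ and $z_{s,t+1}$, giving $z$ the probability $1/(2^{t+1}-1)$. The means are correct, and on each return to $z$ the process starts again. The probability of never returning from $z_{s,1}$ is
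$$\prod_{t\ge1}\frac{1-2^{-t}}{1-2^{-t-1}}=\frac12 .$$
Hence the process converges almost surely to one of the $z_s\in G_b$, and Theorem 2 applies. \hfill$\Box$

\gap {\bf Remark.} The horizon beyond which deviations gain little depends here on the history. This can be avoided at the price of an $\eps$. Let Player One announce the index $s$ of a joint plan in the first few stages, by successive splittings of $p$ into two points. Then use the strategies of Theorem 2 for the constant bimartingale at $z_s$, but with all blocks of one length $L$. By (i)--(iii), after every history a deviation gains $O(L^{-1/2}+L/T)$ in the $T$-stage payoff. Discounted payoffs are averages of $T$-stage payoffs. So for large $L$ this one assessment is $\eps$-optimal after every history and for all discount factors near $1$.

\gap We turn to the situation that motivated Simon, Spie\.z and Toru\'nczyk (2020, 2021). Take a finite game tree with perfect recall, in which Nature's moves have positive probabilities and payoffs are given at the terminal points. Let ${\cal Q}$ be a partition of the terminal points. Attach to each $C\in{\cal Q}$ a repeated game $\Gamma_C$ with state set $C$, whose informed player $n(C)$ may depend on $C$. On arrival at $t\in C$ the set $C$ is announced, Player $n(C)$ is told $t$, and $\Gamma_C$ is played. The payoffs of the two parts are added.

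Assume that each player other than $n(C)$ has met the same information sets and taken the same actions on the way to all points of $C$. Neither his information nor his own actions then affect the conditional distribution on $C$. He may therefore be credited with his expected payoff in $\Gamma_C$ at every point of $C$.

\gap {\bf Theorem 4.} {\it There are behaviour strategies $\rho$ in the tree, beliefs $\nu$ at its information sets, priors $p_C\in\Delta(C)$, and sequential equilibria of the games $\Gamma_C(p_C)$ with payoffs $(y_C,\beta_C)$, such that:

a) $(\rho,\nu,(p_C))$ is a limit of completely mixed profiles together with the conditional probabilities that they induce;

b) $\rho$ is sequentially rational for $\nu$ when at each $t\in C$ we add $y_C^t$ to the payoff of Player $n(C)$ and $\beta_{C,n}$ to that of every other player $n$.}

\gap {\it Proof.} Enlarge the fixed point problem in the proof of Theorem 1. Add a variable $\rho$ that gives each action in the tree probability at least $\eps$. For each $C$ take its own message set and its own variables $x$ and $\gamma_q$, with the prior $p_C$ induced by $\rho$. The numbers $y_C^t=\max_qA^t(\gamma_q)$ and $\beta_{C,n}=\sum_q\lambda_q\,p_q\cdot B_n(\gamma_q)$ are continuous in these variables. At each information set, require the mixed action to be an $\eps$-constrained best reply to the rest of $\rho$, with these numbers treated as constants. (This is a myopic equilibrium condition in the sense of the papers just cited.) Kakutani's theorem applies as before.

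Take the two limits as before. Property a) is preserved, and no player can gain by changing $\rho$ at a single information set. By the one-deviation principle for consistent assessments (Hendon, Jacobsen and Sloth 1996), this gives b). For each $C$ we obtain a joint plan at $p_C$ with payoff $(y_C,\beta_C)$ and with $y_C$ tight. By Theorem 2 and tightness, $(y_C,\beta_C)$ is the payoff of a sequential equilibrium, for the absent types as well as the present ones. \hfill$\Box$

\section{Credible threats}

From now on $N=2$, and we drop the index of Player Two from $B$, $b$ and $\beta$. Fact 1 rests on the threat of holding him to $\vex b(p)$. Player One splits $p$ into posteriors $p_s$ and then holds him to $b(p_s)$. Suppose instead that the splitting is still unrestricted, but that it must be followed by a point of $G_b$. This leads to
$$\psi(p)=\min\Big\{\sum_s\lambda_s\beta_s\ \Big|\ p=\sum_s\lambda_sp_s,\ \ (y_s,\beta_s,p_s)\in G_b\Big\},$$
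where the sums are finite convex combinations and the $y_s$ need not agree. By Theorem 1 and the compactness of $G_b$, the function $\psi$ is finite, convex and lower semicontinuous. A finite convex function on a simplex is upper semicontinuous (Rockafellar 1970, Theorem 10.2), so $\psi$ is continuous. Clearly $\psi\ge\vex b$ and $G_b\subset G_\psi$.

\gap We prove the bound for a weak notion of perfection. Fix a Banach limit, and evaluate strategies after $h$ by the Banach limit of their $T$-stage payoffs. Let $\alpha(h)$ and $\beta(h)$ be the expected payoffs of the two players under $\sigma$ and $\mu(h)$. Let $y^k(h)$ and $w(h)$ be the suprema of what type $k$ and Player Two can obtain by deviating after $h$.

\gap {\bf Definition:} An assessment is {\em $\eps$-perfect} if it satisfies (\ref{bayes}) and, for all $h$,
$$\mu(h)\cdot y(h)\le\alpha(h)+\eps,\qquad w(h)\le\beta(h)+\eps .$$

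\noi A sequential equilibrium is $\eps$-perfect for every $\eps>0$, and for it the new meanings of $y(h)$ and $\beta(h)$ agree with the old ones. Condition (\ref{bayes}) says in particular that a deviation by Player Two does not by itself change his belief. Given $h$, we write $h_t$ for the random history $t$ stages later. By (\ref{bayes}), for every strategy of Player Two, $\mu(h_t)$ is the conditional distribution of the state given $h_t$, and so it is a martingale.

\gap {\bf Lemma 3.} {\it Assume (\ref{bayes}), and put $p=\mu(h)$. Suppose that $\Ex\Vert\mu(h_t)-p\Vert_1\le\theta$ for all $t$ when $\sigma$ is followed after $h$. Then $y(h)\in Y$, and there is a contract $\gamma$ with}
$$A(\gamma)\le y(h),\qquad|\alpha(h)-p\cdot A(\gamma)|\le\theta,\qquad|\beta(h)-p\cdot B(\gamma)|\le\theta .$$

\noi {\it Proof.} If all types always play an optimal mixed action of the matrix game $q\cdot A$, the $q$-average of their payoffs is at least $a(q)$. Hence $y(h)\in Y$.

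Let $\pi_t$ be the law of the action profile $i^t$ at the $t$-th stage after $h$, and let $\gamma$ be the Banach limit of $(\pi_1+\dots+\pi_T)/T$. Any type can produce the laws $\pi_t$ by drawing a fictitious state from $p$ and imitating that type. So $A(\gamma)\le y(h)$. The expected payoff of Player Two at stage $t$ is $\Ex[\mu(h_t)\cdot B(i^t)]$, which is within $\theta$ of $p\cdot B(\pi_t)$. The same holds for $A$. \hfill$\Box$

\gap {\bf Theorem 5.} {\it For every $\eta>0$ there is $\eps>0$ such that every $\eps$-perfect assessment satisfies $\beta(h)\ge\psi(\mu(h))-\eta$ for all $h$. In a sequential equilibrium, $\beta(h)\ge\psi(\mu(h))$ for all $h$.}

\gap The idea is to look at a history where the inequality is nearly at its worst. A strictly concave correction forces the belief to stay almost still from there on, whatever Player Two does.

\gap {\it Proof.} With $|\cdot|$ the Euclidean norm, put
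$$V(h)=w(h)-\psi(\mu(h))-\sqrt\eps\,|\mu(h)|^2 .$$
This function is bounded. Choose $h$ with $V(h)\le\inf V+\eps$, and let $p=\mu(h)$.

Let Player Two use any strategy after $h$. He can change to nearly optimal continuations after $t$ stages, and finitely many stages do not affect payoffs. Hence $\Ex\,w(h_t)\le w(h)$. Since $\mu(h_t)$ is a martingale and $\psi$ is convex,
$$V(h)-\eps\ \le\ \Ex\,V(h_t)\ \le\ V(h)-\sqrt\eps\ \Ex|\mu(h_t)-p|^2 .$$
Therefore, for every strategy of Player Two and every $t$,
$$\Ex\Vert\mu(h_t)-p\Vert_1\le\theta,\qquad\mbox{where }\theta=|K|^{1/2}\eps^{1/4}.$$

We use this twice. First let him play at every stage an optimal mixed action of the matrix game $p\cdot B$. His expected payoff at stage $t$ is
$$\Ex[\mu(h_t)\cdot B(i^t)]\ \ge\ \Ex[p\cdot B(i^t)]-\theta\ \ge\ b(p)-\theta .$$
Thus $\beta(h)\ge w(h)-\eps\ge b(p)-\theta-\eps$. Next let him conform. Lemma 3 gives a contract $\gamma$ such that, with $y=y(h)\in Y$,
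$$A(\gamma)\le y,\qquad p\cdot y-p\cdot A(\gamma)\le\theta+\eps,\qquad p\cdot B(\gamma)\ge b(p)-2\theta-\eps .$$
With $\theta=\eps=0$ these conditions would put $(y,p\cdot B(\gamma),p)$ in $G_b$, and so give $p\cdot B(\gamma)\ge\psi(p)$. By compactness and the continuity of $b$ and $\psi$, they give $p\cdot B(\gamma)\ge\psi(p)-\delta$, where $\delta$ depends only on $\eps$ and the payoffs, and tends to $0$ with $\eps$.

It follows that $w(h)\ge\beta(h)\ge\psi(p)-\delta-\theta$, and so $V(h)\ge-\delta-\theta-\sqrt\eps$. For an arbitrary history $h'$ we now have
$$\beta(h')-\psi(\mu(h'))\ \ge\ V(h')-\eps\ \ge\ V(h)-2\eps\ \ge\ -\delta-\theta-\sqrt\eps-2\eps ,$$
and the right side tends to $0$ with $\eps$. \hfill$\Box$

\gap In a sequential equilibrium the optimality of each type gives, for all $h$ and $i_1$,
\begin{equation}\label{ic}
\sum_{i_2}\sigma_2(h)(i_2)\,y^k(h,i_1,i_2)\le y^k(h),\quad\mbox{with equality if }\sigma_1^k(h)(i_1)>0 .
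\end{equation}

\noi {\bf Theorem 6.} {\it Let $p$ have full support. If $(y,\beta,p)\in G_b^*$, then $(y,\beta)$ is a sequential equilibrium payoff of $\Gamma(p)$. If $(y,\beta)$ is such a payoff, then $(y,\beta,p)\in G_\psi^*$.}

\gap {\it Proof.} The first statement is part of Theorem 2. For the second, put $\hat y(\emptyset)=y(\emptyset)$. Given $\hat y(h)$ with $y(h)\le\hat y(h)\le1$, inequality (\ref{ic}) lets us choose vectors $\hat y(h,i)$ with $y(h,i)\le\hat y(h,i)\le1$ and
$$\sum_{i_2}\sigma_2(h)(i_2)\,\hat y(h,i_1,i_2)=\hat y(h)\qquad\mbox{for every }i_1 .$$
Label each history of positive probability by $(\hat y(h),\beta(h),\mu(h))$. Regard each stage as a signalling step, in which $i_1$ is disclosed, followed by a lottery step, in which $i_2$ is disclosed. By (\ref{bayes}) this defines a bimartingale.

Both $\mu\cdot\hat y$ and $\mu\cdot y=\alpha$ are martingales. They start at the same value and $\hat y\ge y$, so $\mu\cdot\hat y=\alpha$ at all these histories. Let $\mu_\infty$ be the limit of the beliefs, and put
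$$\theta(h)=\Ex\big[\,\Vert\mu_\infty-\mu(h)\Vert_1\mid h\big].$$
By Jensen's inequality, Lemma 3 applies at $h$ with this $\theta$. Since $\Ex\,\theta(h_t)\to0$, almost surely $\liminf_t\theta(h_t)=0$. By Lemma 3 and compactness, the limit of the labels lies almost surely in $G$. By Theorem 5 it lies in $G_\psi$. \hfill$\Box$

\gap {\bf Corollary 1.} {\it If $b$ is convex and $p$ has full support, the sequential and the uniform equilibria of $\Gamma(p)$ have the same payoffs. This is so if $B$ does not depend on the state, or does not depend on the action of Player One.}

\gap {\it Proof.} Here $G_b=G_{\vex b}$, so Fact 1 and Theorem 6 apply. In the two cases named, $b$ is constant or a maximum of linear functions. \hfill$\Box$

\gap {\bf Corollary 2.} {\it For every game with payoffs close enough to those of Example 1, and with the same prior, the following holds. Playing $(U,L)$ forever is the outcome of a uniform equilibrium and gives Player Two less than $\frac1{10}$. Yet for small $\eps$ every $\eps$-perfect assessment gives him more than $\frac15$.}

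\gap {\it Proof.} We use the unscaled payoffs of Example 1, and write $p$ for the probability of State 1. In that game $a=0$ and $b(p)=\min\{p,6p-2\}$. Let $\gamma$ witness a point $(y,\beta,p)$ of $G_b$. It pays Player One at least $0$, so it gives $D$ a frequency $d\le\frac14$. For $p\le\frac13$ we get $\beta\ge d(6p-2)\ge(3p-1)/2$. For $p\ge\frac13$ we get $\beta\ge b(p)\ge(3p-1)/2$. Hence $\psi(\frac12)\ge\frac14$.

The number $\psi(\frac12)$ is lower semicontinuous as a function of the payoffs. Indeed, its minimum is attained with at most three points, and the conditions defining $G_b$ are closed jointly in the payoffs and the point. So $\psi(\frac12)>\frac15$ in all nearby games, and Theorem 5 applies.

In nearby games $(U,L)$ is still the best outcome for Player One in both states, and it pays Player Two nearly $0$. The threat described in Example 1 holds him to nearly $-\frac12$. So $(U,L)$ remains the outcome of a uniform equilibrium. \hfill$\Box$

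\gap The bound $\frac14$ is attained in Example 1. Let Player One disclose the state, and let the contracts be $\frac34(U,L)+\frac14(D,L)$ in State 0 and $(U,R)$ in State 1. This is a joint plan with $y=(0,0)$ and $\beta=\frac14$.

That equilibrium can in turn serve as a threat. It supports alternating between $(U,L)$ and $(U,R)$ without any disclosure, although this pays Player Two only $\frac14<b(\frac12)$. So some threats that use information are credible. The next theorem shows that, with boundedly many informative stages, this is the only further mechanism.

\gap {\bf Definition:} A history $h$ is {\em informative} if the types present at $\mu(h)$ do not all use the same mixed action at $h$. An assessment is {\em finitely revealing} if the number of informative histories along a play is bounded, over all plays.

\gap A {\em $y$-section} or {\em $p$-section} of a set of triples is its part with a given value of $y$ or of $p$. Let $E$ be the smallest set of triples such that
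\begin{itemize}
\item[(a)] $G_b\subset E$;
\item[(b)] all $y$-sections and all $p$-sections of $E$ are convex;
\item[(c)] if $(y,\beta,p)\in E$, $(y',\beta',p)\in G$ and $\beta'\ge\beta$, then $(y',\beta',p)\in E$.
\end{itemize}
We also define an increasing sequence of sets, starting with $E_0=G_b$. Let $F_j$ be obtained from $E_{j-1}$ by taking the convex hull of each $y$-section. Let $\varphi_j(p)$ be the smaller of $b(p)$ and $\min\{\beta\mid(y,\beta,p)\in F_j\mbox{ for some }y\}$, where an empty minimum is $+\infty$. Let $E_j$ be obtained from $F_j\cup G_{\varphi_j}$ by taking the convex hull of each $p$-section. By Carath\'eodory's theorem and induction, all these sets are compact and semi-algebraic. Each $E_j$ has convex $p$-sections.

\gap {\bf Theorem 7.} {\it Let $p$ have full support. The following are equivalent:

1) $(y,\beta)$ is the payoff of a finitely revealing sequential equilibrium of $\Gamma(p)$;

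2) $(y,\beta,p)\in E_j$ for some $j$;

3) $(y,\beta,p)\in E$.}

\gap {\it Proof.} That 2) implies 3) is immediate by induction.

\gap {\it 3) implies 1).} For any $p$, call $(y,\beta,p)$ {\em realized} if $\Gamma(p)$ has a finitely revealing sequential equilibrium with passive beliefs whose payoff $(\bar y,\beta)$ satisfies $\bar y\le y$ and $p\cdot\bar y=p\cdot y$. For $p$ of full support this forces $\bar y=y$. It suffices to show that the realized triples satisfy (a), (b) and (c). In each construction below, consistency follows from Lemma 1.

For (a), apply Theorem 2 to a constant bimartingale. No history is informative.

For (b), let $z=\lambda z_0+(1-\lambda)z_1$, with $z_0,z_1$ realized and $0<\lambda<1$. Suppose first that they have the same $y$. At the first stage Player One sends a bit $s$, and then the equilibrium realizing $z_s$ is played. A present type $k$ sends $0$ with probability $\lambda p_0^k/p^k$, so that the posterior is $p_s$. She gets $y^k$ from each bit that she uses, and at most $y^k$ from any other. An absent type sends the bit that is better for her.

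Suppose next that $z_0$ and $z_1$ have the same $p$. Both players send fair bits, whose sums modulo $2$ are the binary digits of a uniform random number. They stop once it is known whether this number is below $\lambda$, and then play the corresponding equilibrium. Neither player can influence the result or the duration, which has a geometric tail.

For (c), take the strategies of Theorem 2 for the constant bimartingale at $(y',\beta',p)$, with two changes. Omit the trembles. Whenever Player Two is due to be punished, switch forever to the equilibrium realizing $(y,\beta,p)$. Until the switch the belief is $p$ and no history is informative.

The switch never occurs while Player Two conforms. So step 5) of that proof, which does not use the inequality $\beta'\ge b(p)$, still applies to Player One. Player Two gets $\beta'$ per stage up to the switch, apart from a total error $O(\sqrt T)$. For every $\eps>0$ there is $T_0$ such that, after the switch, he can average at most $\beta+\eps\le\beta'+\eps$ over any horizon longer than $T_0$. So he does not gain by deviating.

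\gap {\it 1) implies 2).} We first note that each of the sets $G_{\varphi_j}$, $F_j$ and $E_j$ is {\em closed under raising}: it is preserved when the coordinates $y^k$ of absent types are increased within $[-1,1]$. This is clear for $G_{\varphi_j}$ and $G_b$. It passes to hulls of $y$-sections, because a type absent in a convex combination is absent in each term. It passes to hulls of $p$-sections, because we can move $y^k$ in each term the same fraction of the way to $1$.

Put $z(h)=(y(h),\beta(h),\mu(h))$. Say that $h$ has {\em rank at most $j$} if every play through $h$ has at most $j$ informative histories from $h$ on. We prove by induction that then $z(h)\in E_j$. Write $p=\mu(h)$.

For $j=0$ the belief stays at $p$ as long as Player One conforms. Lemma 3 with $\theta=0$ gives $z(h)\in G$. Player Two can secure $b(p)$, so $z(h)\in G_b$.

Let $j\ge1$, and suppose first that $h$ is informative. Fix an action $i_1$ of positive probability. The points $z(h,i_1,i_2)$ lie in one $p$-section of $E_{j-1}$, and so does their mean under $\sigma_2(h)$. By (\ref{ic}), the first coordinate of this mean is at most $y(h)$, with equality for the types present after $i_1$. So we may raise it to $y(h)$. Averaging over $i_1$ gives $z(h)\in F_j$.

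For a general $h$ of rank at most $j$, let $\tau$ be the number of stages until the first informative history, possibly infinite. Up to that history the belief is $p$. Player Two can play an optimal mixed action of $p\cdot B$ until then, and conform afterwards. On $\{\tau<\infty\}$ he reaches a history whose triple lies in $F_j$, by the previous paragraph. By dominated convergence this strategy pays at least
$${\rm Prob}(\tau=\infty)\,b(p)+\Ex[\beta(h_\tau);\,\tau<\infty]\ \ge\ \varphi_j(p).$$
Hence $\beta(h)\ge\varphi_j(p)$. The same inequality holds at every history reached from $h$ before time $\tau$.

Now let both players conform, and stop the process $z(h_t)$ at $\tau$. By (\ref{ic}) the coordinates $y^k$ of the present types are martingales, as is $\beta$, and those of the absent types are supermartingales. So the stopped process converges almost surely. On $\{\tau<\infty\}$ its limit is in $F_j$. On $\{\tau=\infty\}$ its limit is in $G$, by Lemma 3 as in the proof of Theorem 6, and hence in $G_{\varphi_j}$. The last coordinate is always $p$, so the expectation of the limit lies in $E_j$. The point $z(h)$ is obtained from this expectation by raising. \hfill$\Box$

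\section{Further problems}

The main question left open is to describe the sequential equilibrium payoffs when there is no bound on the number of informative stages. The induction in Theorem 7 then has no starting point, because threats may refer to one another in a cycle while the belief performs a random walk. Theorem 6 confines the answer between $G_b^*$ and $G_\psi^*$. The function $\psi$ ignores whether Player One is willing to make the disclosure that it calls for, so we do not expect the outer bound to be exact in general.

\gap A second question concerns discounting. The Remark in Section 3 gives assessments that are $\eps$-optimal after every history for patient players. Does every game have a payoff in $G_b^*$ that is a limit of exact sequential equilibrium payoffs as the discount factor tends to $1$?

\gap Finally, we have assumed throughout that actions are observed. Simon, Spie\.z and Toru\'nczyk (2002) obtained Nash equilibria for a class of games with state dependent signals. There a punishment may reveal information through the signals even when the actions do not depend on the state. It would be interesting to know whether those games have sequential equilibria, and what takes the place of $\psi$ in them.

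\section{References}

\begin{description}

\item Aumann, R. J. and Hart, S. (1986), Bi-Convexity and Bi-Martingales, {\it Israel Journal of Mathematics}, {\bf 54}, pp. 159--180.

\item Aumann, R. J. and Maschler, M. (1995), {\it Repeated Games with Incomplete Information}, with the collaboration of R. E. Stearns, MIT Press.

\item Aumann, R. J. and Shapley, L. S. (1994), Long-Term Competition: A Game-Theoretic Analysis, in {\it Essays in Game Theory in Honor of Michael Maschler}, ed. N. Megiddo, Springer, pp. 1--15.

\item Bergin, J. (1989), A Characterization of Sequential Equilibrium Strategies in Infinitely Repeated Incomplete Information Games, {\it Journal of Economic Theory}, {\bf 47}, pp. 51--65.

\item Blackwell, D. (1956), An Analog of the Minimax Theorem for Vector Payoffs, {\it Pacific Journal of Mathematics}, {\bf 6}, pp. 1--8.

\item Cripps, M. W. and Thomas, J. P. (2003), Some Asymptotic Results in Discounted Repeated Games of One-Sided Incomplete Information, {\it Mathematics of Operations Research}, {\bf 28}, pp. 433--462.

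\item Hart, S. (1985), Nonzero-Sum Two-Person Repeated Games with Incomplete Information, {\it Mathematics of Operations Research}, {\bf 10}, pp. 117--153.

\item Hendon, E., Jacobsen, H. J. and Sloth, B. (1996), The One-Shot-Deviation Principle for Sequential Rationality, {\it Games and Economic Behavior}, {\bf 12}, pp. 274--282.

\item H\"orner, J. and Lovo, S. (2009), Belief-Free Equilibria in Games with Incomplete Information, {\it Econometrica}, {\bf 77}, pp. 453--487.

\item Kreps, D. M. and Wilson, R. (1982), Sequential Equilibria, {\it Econometrica}, {\bf 50}, pp. 863--894.

\item P\k{e}ski, M. (2008), Repeated Games with Incomplete Information on One Side, {\it Theoretical Economics}, {\bf 3}, pp. 29--84.

\item P\k{e}ski, M. (2014), Repeated Games with Incomplete Information and Discounting, {\it Theoretical Economics}, {\bf 9}, pp. 651--694.

\item Rockafellar, R. T. (1970), {\it Convex Analysis}, Princeton University Press.

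\item Rubinstein, A. (1994), Equilibrium in Supergames, in {\it Essays in Game Theory in Honor of Michael Maschler}, ed. N. Megiddo, Springer, pp. 17--27.

\item Simon, R. S., Spie\.z, S. and Toru\'nczyk, H. (1995), The Existence of Equilibria in Certain Games, Separation for Families of Convex Functions and a Theorem of Borsuk--Ulam Type, {\it Israel Journal of Mathematics}, {\bf 92}, pp. 1--21.

\item Simon, R. S., Spie\.z, S. and Toru\'nczyk, H. (2002), Equilibrium Existence and Topology in Some Repeated Games with Incomplete Information, {\it Transactions of the American Mathematical Society}, {\bf 354}, pp. 5005--5026.

\item Simon, R. S., Spie\.z, S. and Toru\'nczyk, H. (2020), Myopic Equilibria, the Spanning Property and Subgame Bundles, arXiv preprint, July 2020.

\item Simon, R. S., Spie\.z, S. and Toru\'nczyk, H. (2021), Games of Incomplete Information and Myopic Equilibria, {\it Israel Journal of Mathematics}; arXiv:1801.02444.

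\item Sorin, S. (1983), Some Results on the Existence of Nash Equilibria for Non-Zero Sum Games with Incomplete Information, {\it International Journal of Game Theory}, {\bf 12}, pp. 193--205.

\end{description}

\end{document}
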